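# The next-to-extremal term of sutured Floer homology, and Sivek's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Decomposing a balanced sutured manifold along a surface picks out an extremal summand of its sutured Floer homology. We prove that the adjacent summand is at least $\ell$ times as large, where $\ell$ counts the boundary tori that the surface meets as a Seifert surface would. In particular, $\dim\widehat{HFK}(K,g-1)\ge\dim\widehat{HFK}(K,g)$ for every knot of genus $g\geq1$. This proves a conjecture of Sivek and answers a question of Baldwin and Vela-Vick.

## 1. Introduction

We work over $\mathbb F=\mathbb Z/2$.

### Previous results

Juhász [J1] defined the sutured Floer homology $SFH(M,\gamma)$ of a balanced sutured manifold. He showed that it is unchanged by product decompositions and vanishes for irreducible non-taut manifolds. He conjectured that for a Seifert surface complement it is the top term of knot Floer homology. In [J2] he proved this conjecture, non-vanishing for taut manifolds, and a general decomposition theorem, which we now recall.

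The set $\mathrm{Spin}^c(M,\gamma)$ is affine over $H_1(M)$, so each class in $H^1(M;\mathbb Z)$ gives a relative $\mathbb Z$-grading on $SFH(M,\gamma)$. A decomposing surface $S$ is *good* if it has no closed components and every component of $\partial S$ meets the sutures $s(\gamma)$. Suppose $(M,\gamma)\rightsquigarrow^S(M',\gamma')$ with $S$ good. After a shift, and with a fixed sign convention, the grading dual to $[S]$ satisfies
$$SFH(M,\gamma)=\bigoplus_{k=0}^{n}SFH_k,\qquad SFH_0\cong SFH(M',\gamma'),\qquad n=\tfrac12|\partial S\cap s(\gamma)|-\chi(S).\tag{1}$$
See [J2, J3, Z1] and Proposition 3.2. A product disc has $n=0$, which recovers the product decomposition lemma of [J1].

Formula (1) gives no lower bound for $SFH_1$, and finding one has been open even for knots in $S^3$. Baldwin and Vela-Vick [BV] asked whether $\widehat{HFK}(K,g-1)\neq0$ for every knot of genus $g>0$. Sivek proposed the stronger inequality
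$$\dim\widehat{HFK}(K,g-1)\ \ge\ \dim\widehat{HFK}(K,g);$$
see [BV] and [Zh, Conjecture 1.1]. It was known for:

- thin knots and closures of 3-braids (see [Zh]), and L-space knots [HW];
- fibred knots [BV], with an extension to fibred links in [BD];
- knots whose top term lies in a single $\mathbb Z/2$-grading, over $\mathbb Q$ [N];
- knots with $w$-avoiding exterior [BW];
- knots of oriented or unoriented torsion order one [Zh].

### New results

Let $\ell(S)$ be the number of components $T$ of $\partial M$ such that:

- $T$ is a torus carrying exactly two sutures;
- $S\cap T$ is a single curve, meeting each suture once;
- this curve does not bound a disc component of $S$.

Nothing is assumed about the other components of $\partial M$.

**Theorem A.** *Let $(M,\gamma)$ be a connected balanced sutured manifold, and let $(M,\gamma)\rightsquigarrow^S(M',\gamma')$ with $S$ good. Then*
$$\dim SFH_1\ \ge\ \ell(S)\cdot\dim SFH(M',\gamma').$$
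*In particular, $\dim SFH(M,\gamma)\ge(\ell(S)+1)\dim SFH(M',\gamma')$.*

The next theorem strengthens non-vanishing for taut manifolds and does not mention a surface. Its homological hypothesis holds for every submanifold of a rational homology sphere.

**Theorem B.** *Let $(M,\gamma)$ be connected, balanced and taut, and suppose that $H_2(M)\to H_2(M,\partial M)$ is zero. Let $\alpha\in H^1(M;\mathbb Z)$. Let $\ell$ be the number of incompressible boundary tori that carry exactly two sutures, with $\alpha=\pm1$ on these sutures. If $h_j$ is the dimension of $SFH(M,\gamma)$ in $\alpha$-grading $j$, and $j_0$ is maximal with $h_{j_0}\ne0$, then $h_{j_0-1}\ge\ell\,h_{j_0}$.*

**Corollary C.**

1. *Let $K$ be a knot in any closed connected oriented 3-manifold $Y$, with a Seifert surface $R$ of genus $g\ge1$. Then*
$$\dim\widehat{HFK}(Y,K,[R],g-1)\ \ge\ \dim\widehat{HFK}(Y,K,[R],g).$$
*In particular, Sivek's conjecture holds, and $\widehat{HFK}(K,g(K)-1)\neq0$ for every nontrivial $K\subset S^3$.*
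2. *Let $L\subset S^3$ be a non-split oriented link with $\ell\ge2$ components and top Alexander grading $j_0$. Then*
$$\dim\widehat{HFK}(L,j_0-1)\ \ge\ \ell\cdot\dim\widehat{HFK}(L,j_0).$$

The constant $\ell$ is optimal for every $\ell$. A prime non-split positive braid link with $\ell$ components has top dimension $1$ and next-to-top dimension $\ell$ [CH].

Our inequalities concern total dimensions over $\mathbb F$. We do not track the Maslov grading, which [N] and [Zh] do in their special cases.

### Method

Cutting along $S$ gives a bordered sutured bimodule whose Hochschild homology is $SFH(M,\gamma)$. This idea is due to Lipshitz, Ozsváth and Thurston [LOT], and a sutured instance appears in [AGW]. The summand $SFH_1$ involves only a small algebra $A$ of triangular matrices.

Section 2 proves a lower bound for the Hochschild homology of any $A$-bimodule that fixes certain "boundary" modules. Section 4 verifies this hypothesis by adding a boundary component to $S$ and using the symmetry that exchanges it with the old one.

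The triangle (2) below is a concrete form of the relative Calabi–Yau structure on the Fukaya category of a surface (compare [BrD]). Formula (3) is the Cardy condition. We prove both directly. Our use of two maps with zero composite is modelled on Ni's argument [N].

## 2. An inequality for Hochschild homology

### Conventions

Modules are ungraded right differential modules. We write $D(A)$ and $D(A^e)$ for the derived categories of modules and bimodules. These are triangulated with trivial shift: ungraded modules are the same as dg modules over $A[u^{\pm1}]$ with $\deg u=1$.

We always replace a bimodule $N$ by a semi-projective resolution. Then
$$HH(N)=H\big(N/[A,N]\big),\qquad \Phi_N=-\otimes_AN:D(A)\to D(A).$$

In characteristic 2, a chain endomorphism of a finite-dimensional differential vector space has the same trace as the induced map on homology. Indeed, its traces on the boundaries and on the chains modulo cycles are equal, so they cancel.

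### The algebra

An *arc diagram* $\mathcal Z$ consists of oriented intervals $Z_s$ containing $2n$ marked points in total, matched in pairs $\{p,\bar p\}$. Its surface is obtained from $\bigsqcup Z_s\times[0,1]$ by attaching an oriented band at each $\{p,\bar p\}\times\{0\}$. Every boundary circle is required to contain some $Z_s\times\{1\}$.

Call $s$ *solitary* if $Z_s$ contains a marked point and is the only interval on its boundary circle. A component of the surface containing a solitary interval is not a disc, so it has $\chi\le0$. It therefore has at least as many bands as intervals.

Let $B_s$ be the space of row vectors with basis $b_p$, for the marked points $p\in Z_s$. Write $\rho_{pq}$ for the matrix units. Let $A$ be the algebra, with zero differential, spanned by
$$e_p=\rho_{pp}+\rho_{\bar p\bar p}\qquad\text{and}\qquad\rho_{pq}\quad(p<q\text{ in the same interval}).$$
We call this the standard basis of $A$. Each $B_s$ is an $A$-module.

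For $p\in Z_s$, the map $e_pA\to B_s$ sending $e_p$ to $b_p$ has image $\langle b_q:q\ge p\rangle$. Its kernel is $\langle\rho_{\bar pq}:q>\bar p\rangle\cong\langle b_q:q>\bar p\rangle$.

Let $p_0$ be the first point of $Z_s$, and let $p_{j+1}$ be the point following $\bar p_j$. This rule is injective and never returns $p_0$. So the sequence stops at some $p_d$ for which $\bar p_d$ is the last point of an interval. We obtain a finite projective resolution
$$P_s=\bigoplus_{j=0}^d\xi_jA\longrightarrow B_s,\qquad \xi_jA\cong e_{p_j}A,\qquad \partial\xi_{j+1}=\xi_j\rho_{\bar p_jp_{j+1}},\qquad \xi_0\mapsto b_{p_0}.$$
The sequence follows the boundary of the surface. Hence, if $s$ is solitary, $\bar p_d$ is the last point of $Z_s$ itself.

**Lemma 2.1.** *Let $s$ be solitary. Then $\mathrm{Hom}_{D(A)}(B_s,B_{s'})=0$ for $s'\ne s$. The algebra $\mathrm{End}_{D(A)}(B_s)$ has basis $1,x_s$, where $x_s:P_s\to B_s$ sends $\xi_d$ to $b_{\bar p_d}$ and the other generators to zero. In particular, this algebra is commutative.*

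*Proof.* The complex $\mathrm{Hom}_A(P_s,\bigoplus B_{s'})$ has basis $[\xi_j\mapsto b_{p_j}]$ and $[\xi_j\mapsto b_{\bar p_j}]$, for $0\le j\le d$. For $j<d$ the differential sends $[\xi_j\mapsto b_{\bar p_j}]$ to $[\xi_{j+1}\mapsto b_{p_{j+1}}]$. It kills the other basis elements. Only $[\xi_0\mapsto b_{p_0}]$ and $[\xi_d\mapsto b_{\bar p_d}]$ survive. ∎

**Definition.** A bimodule $N$ *fixes* a solitary interval $s$ *with multiplicity $r$* if there is an isomorphism $\psi_s:\Phi_N(B_s)\to V\otimes B_s$, with $V=\mathbb F^r$, such that
$$\psi_s\,\Phi_N(x_s)\,\psi_s^{-1}=1\otimes x_s+\theta_s\otimes1\quad\text{for some }\theta_s\in\mathrm{End}(V).$$

**Theorem 2.2.** *Let $\mathcal T$ be a set of $\ell$ solitary intervals, each fixed by $N$ with multiplicity $r$. Then $\dim HH(N)\ge\ell r$.*

*Proof.* The components of the surface split $A$ as a product, with central idempotents $1_j$. We have $HH(N)=\bigoplus_j HH(1_jN1_j)$, and the hypothesis passes to each $1_jN1_j$. So we may assume that the surface is connected and $\ell\ge1$. Then $n\ge\ell$.

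We induct on $r$, the case $r=0$ being trivial. Put $P=\bigoplus_sP_s$, summing over all intervals.

**Step 1: an exact triangle.** Give $E=\bigoplus_s\mathrm{End}_{\mathbb F}(P_s)$ and the linear dual $A^*$ the bimodule structures
$$(a\varphi a')(y)=\varphi(ya)a',\qquad(a\lambda a')(c)=\lambda(a'ca).$$
Define chain maps of bimodules
$$A\xrightarrow{\ \iota\ }E\xrightarrow{\ t\ }A^*,\qquad\iota(a)(y)=ya,\qquad t(\varphi)(c)=\mathrm{tr}_P\big(y\mapsto\varphi(y)c\big).\tag{2}$$
On homology they are given by the same formulas, with $B_s$ in place of $P_s$.

Every element of $A$ has trace zero on $\bigoplus B_s$, so $t\iota=0$. The map $H(\iota)$ is injective. The map $H(t)$ is its transpose under the trace form, so it is surjective. Finally, if $Z_s$ has $m_s$ marked points, then
$$\dim A=n+\sum_s\binom{m_s}2=\tfrac12\sum_sm_s^2=\tfrac12\dim H(E).$$
Thus (2) induces a short exact sequence on homology. So $\mathrm{Cone}(\iota)\to A^*$ is a quasi-isomorphism, and (2) extends to an exact triangle in $D(A^e)$.

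**Step 2: two obstruction classes.** Let $f_s:P_s\to P_s\otimes_AN$ and $g_s:P_s\otimes_AN\to P_s$ be $A$-linear chain maps. Put $f=\bigoplus f_s$ and $g=\bigoplus g_s$. List all the generators of $P$ as $\xi_i$, with idempotents $e_i$, and write
$$f(\xi_i)=\sum_j\xi_j\otimes\nu_{ji},\qquad\nu_{ji}\in e_jNe_i.$$
If $D$ is the matrix of the differential of $P$, then $\partial\nu=D\nu+\nu D$. So $\sum_i\nu_{ii}$ is a cycle in $N/[A,N]$. Call its class $\tau(f)\in HH(N)$.

The formula $\tilde g(m)(y)=g(y\otimes m)$ defines a bimodule chain map $\tilde g:N\to E$. Under the identification $\mathrm{Hom}_{A^e}(N,A^*)=(N/[A,N])^*$, the map $t\tilde g$ becomes the functional $m\mapsto\mathrm{tr}_P\,\tilde g(m)$. Call its class $\tau'(g)\in HH(N)^*$.

*(a) If $\tau'(g)=0$, there is $\varepsilon:N\to A$ in $D(A^e)$ inducing $g_s$ on every $B_s$.*

In this case $t\tilde g$ is null-homotopic. By (2), $\tilde g=\iota\varepsilon$ for some $\varepsilon$. Tensor this equation with $P_s$ and compose with the evaluation map $P_s\otimes_AE\to P_s$. This gives $g_s=1\otimes\varepsilon$.

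*(b) If $\tau(f)=0$, there is $\eta:A\to N$ in $D(A^e)$ inducing $f_s$ on every $B_s$.*

View $f$ as a cycle in $E\otimes_AN=\bigoplus_s\mathrm{Hom}_{\mathbb F}(P_s,P_s\otimes_AN)$. It commutes with $A$, so it defines a bimodule chain map $\tilde f:A\to E\otimes_AN$ with $\tilde f(1)=f$.

Let $c$ run over the standard basis of $A$, with dual basis $c^*$. Define a chain map
$$\kappa:N\to A^*\otimes_AN,\qquad\kappa(m)=\sum_cc^*\otimes mc.$$
In $A^*\otimes_{\mathbb F}A$ we have $\sum c^*a\otimes c=\sum c^*\otimes ac$ and $\sum ac^*\otimes c=\sum c^*\otimes ca$. Hence $\kappa(am)=\kappa(ma)$ and $a\kappa(m)=\kappa(m)a$. So $\kappa$ induces a chain map
$$N/[A,N]\to\mathrm{Hom}_{A^e}(A,A^*\otimes_AN).$$
Computing the trace in the basis $\{\xi_ic:e_ic=c\}$ of $P$ gives
$$(t\otimes1)(f)=\sum_{i}\sum_{c}c^*\otimes\nu_{ii}c=\kappa\Big(\sum_i\nu_{ii}\Big).$$
If $\tau(f)=0$, then $(t\otimes1)\tilde f$ is therefore null-homotopic. The triangle (2), tensored with $N$, gives $\tilde f=(\iota\otimes1)\eta$ for some $\eta$. Evaluating as in (a) gives $f_s=1\otimes\eta$.

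*(c) We have*
$$\langle\tau'(g),\tau(f)\rangle=\mathrm{tr}\Big(h\mapsto g\circ\Phi_N(h)\circ f\ \text{ on }\ \mathrm{End}_{D(A)}\big(\textstyle\bigoplus B_s\big)\Big).\tag{3}$$

We may compute the right side on the complex $\mathrm{Hom}_A(P,P)=\bigoplus_jPe_j$. There the operator is $(y_j)_j\mapsto\big(\sum_jg(y_j\otimes\nu_{ji})\big)_i$. Its trace is $\sum_i\mathrm{tr}_P\,\tilde g(\nu_{ii})$, which is the left side.

**Step 3: counting ranks.** Let $U=\bigoplus_{s\in\mathcal T}V$, which has dimension $\ell r$. For $v=(v_s)\in U$ and $w=(w_s)\in U^*$, put
$$f_s=\psi_s^{-1}\circ(v_s\otimes1),\qquad g_s=(w_s\otimes1)\circ\psi_s\qquad(s\in\mathcal T),$$
and put $f_s=g_s=0$ for $s\notin\mathcal T$. Choose chain-level representatives depending linearly on $v$ and $w$. We obtain linear maps
$$\tau:U\to HH(N),\qquad\tau':U^*\to HH(N)^*.$$

By Lemma 2.1, only the spaces $\mathrm{End}(B_s)$ with $s\in\mathcal T$ contribute to (3). On such a space the operator is
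$$1\mapsto w_s(v_s)\,1,\qquad x_s\mapsto w_s(v_s)\,x_s+w_s(\theta_sv_s)\,1.$$
Its trace is $2w_s(v_s)=0$. So the images of $\tau$ and $\tau'$ annihilate each other, and
$$\dim HH(N)\ge\operatorname{rank}\tau+\operatorname{rank}\tau'.$$

Suppose that $\ker\tau\subset U$ and $\ker\tau'\subset U^*$ annihilate each other. Then their dimensions sum to at most $\ell r$. The two ranks therefore sum to at least $\ell r$, and we are done.

**Step 4: splitting off the identity bimodule.** Otherwise there are $v\in\ker\tau$, $w\in\ker\tau'$ and $s_0\in\mathcal T$ with $w_{s_0}(v_{s_0})=1$. Take $\varepsilon$ and $\eta$ from (a) and (b), and put $z=\varepsilon\eta:A\to A$. For $s\in\mathcal T$, the morphism $z$ induces the scalar $w_s(v_s)$ on $B_s$.

On $H(A)=A$, the morphism $z$ is multiplication by a central element $z_0$. By naturality with respect to module maps $A\to B_{s_0}$, it also acts on $H(B_{s_0})=B_{s_0}$ by $z_0$. So $z_0$ acts as the identity on $B_{s_0}$.

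Since $z_0$ commutes with every $\rho_{pq}\in A$, its diagonal entries are constant along each interval. They also agree at matched points. By connectedness they all equal $1$, so $z_0$ is invertible. Hence $z$ is an isomorphism, and $w_s(v_s)=1$ for every $s\in\mathcal T$.

It follows that $N\cong A\oplus N'$. The projection $\eta z^{-1}\varepsilon$ onto the first summand acts on $V\otimes B_s$ as $v_sw_s\otimes1$. Therefore $\Phi_{N'}(B_s)\cong\ker(w_s)\otimes B_s$, and $\Phi_{N'}(x_s)$ again has the form $1\otimes x_s+\theta'_s\otimes1$. So $N'$ fixes every $s\in\mathcal T$ with multiplicity $r-1$.

The space $HH(A)$ contains $HH_0(A)=A/[A,A]$, which surjects onto $\mathbb F^n$. By induction,
$$\dim HH(N)=\dim HH(A)+\dim HH(N')\ge n+\ell(r-1)\ge\ell r.\qquad∎$$

## 3. Bordered sutured Floer homology

We use the following results of Zarev [Z1], forgetting the Maslov grading.

- Every sutured surface is parametrized by an arc diagram $\mathcal Z$. The diagram has a differential algebra $\mathcal A(\mathcal Z)=\bigoplus_{k=0}^n\mathcal A(\mathcal Z,k)$, split by the number of strands. Here $\mathcal A(\mathcal Z,0)=\mathbb F$, and $\mathcal A(\mathcal Z,1)$ is the algebra $A$ of Section 2. Disjoint unions give tensor products.
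- A sutured cobordism $W$ from $\mathcal Z_1$ (its left end) to $\mathcal Z_2$ (its right end) has an invariant $(\mathcal A(\mathcal Z_1),\mathcal A(\mathcal Z_2))$-bimodule $N(W)=\widehat{BSDA}_M(W)$. When both ends are empty, this is the sutured Floer complex.
- Gluing gives derived tensor products, $N(W_1\cup W_2)\simeq N(W_1)\otimes^LN(W_2)$. The identity cobordism gives $\mathcal A(\mathcal Z)$ [Z1, Theorems 1 and 2]. The pairing theorem also holds for bimodules of types $AA$ and $DD$; see [LOT] and [Z2, §3].

The bimodule is defined from a Heegaard diagram with $\alpha$-arcs at both ends. The right idempotent of a generator records its occupied right arcs, and the left idempotent records its unoccupied left arcs. The operations count curves whose domains avoid the sutured part of the boundary. Nice diagrams exist, and for these the operations count bigons and rectangles. As usual, we replace $A_\infty$-bimodules by quasi-isomorphic differential bimodules.

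**Lemma 3.1.** *Let $F$ be the surface of $\mathcal Z$. For each interval $s$ there is a cobordism $C_s$ from $\emptyset$ to $F$ with $N(C_s)\simeq B_s$. It depends only on the sutured surface $F$ and the boundary arc $Z_s\times\{1\}$, and not on the parametrization.*

*Proof.* Take a copy of the band surface as a Heegaard surface, with bordered boundary $\bigsqcup Z_{s'}\times\{1\}$. Take the extended cores of the bands as $\alpha$-arcs, and no $\beta$-curves. This describes the cobordism $C=F\times I$ from $\emptyset$ to $F$ in which $R_+$ is a copy of $F$ and $R_-$ consists of discs along the negative boundary arcs. It has one generator, so $N(C)=\mathbb F$, with zero strands.

Now attach one more band at $\partial Z_s\times\{\frac12\}$. Let $\beta$ be the union of its core and $Z_s\times\{\frac12\}$. The resulting cobordism $C_s$ is obtained from $C$ by two handle attachments. A product 1-handle is attached to the sutures near the ends of $Z_s\times\{1\}$. A 2-handle is then attached along the curve in $R_+$ that runs parallel to this arc and over the 1-handle. This description does not involve the parametrization.

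The diagram has one generator $b_p$ for each marked point $p\in Z_s$. The only regions avoiding the sutured boundary are the rectangles between consecutive marked points in $Z_s\times[\frac12,1]$. So the diagram is nice, and apart from the idempotents the only operations are $b_p\rho_{pq}=b_q$. ∎

Now let $S\subset M$ be good. It is a sutured surface whose positive boundary arcs are those of $\partial S\cap R_+(\gamma)$. Parametrize it by an arc diagram $\mathcal Z$, which has $n$ bands with $n$ as in (1). Cutting $M$ along $S$ gives a cobordism $W$ from $\mathcal Z$ to itself. We take its left end to be the copy of $S$ that the decomposition adds to $R_+$.

**Proposition 3.2.** *We have $N(W)=\bigoplus_kN_k$, where $N_k$ is a bimodule over $\mathcal A(\mathcal Z,k)$. The grading dual to $[S]$ can be normalized so that $SFH_k\cong HH(N_k)$. Moreover, $SFH_0\cong H(N_0)\cong SFH(M',\gamma')$.*

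*Proof.* This is the sutured version of [LOT, Theorem 14]. Since $M$ is balanced, each generator of a diagram for $W$ occupies exactly $n$ of the $2n$ arcs. So its left and right idempotents have the same number of strands. This gives the splitting.

Write $\mathcal A=\mathcal A(\mathcal Z)$ and $\mathcal A'=\mathcal A(-\mathcal Z)$. Choose nice admissible diagrams $\mathcal H$ for $W$ and $\mathcal H_I$ for $S\times I$. Let $Q$ be the type $A$ module of $\mathcal H$ with respect to both ends. By niceness it is a differential module over $\mathcal A'\otimes\mathcal A$. Let $Q_I$ be the type $D$ module of $\mathcal H_I$ with respect to both ends. By admissibility it is a semi-projective left $\mathcal A'\otimes\mathcal A$-module.

Gluing $S\times I$ to the left end of $W$ gives $W$ again, and gluing it to both ends gives $M$. Thus
$$N(W)\simeq Q\otimes_{\mathcal A'}Q_I,\qquad SFH(M,\gamma)\cong H\big(Q\otimes_{\mathcal A'\otimes\mathcal A}Q_I\big).$$
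The Hochschild complex of $Q\otimes_{\mathcal A'}Q_I$ is
$$Q\otimes_{\mathcal A'\otimes\mathcal A}\big(\mathrm{Bar}(\mathcal A)\otimes_{\mathcal A}Q_I\big).$$
The augmentation $\mathrm{Bar}(\mathcal A)\otimes_{\mathcal A}Q_I\to Q_I$ is a quasi-isomorphism of semi-projective modules, hence a homotopy equivalence. So $HH(N(W))\cong SFH(M,\gamma)$.

For a generator $\mathbf x$ of the glued diagram, let $k(\mathbf x)$ be the number of right arcs of $\mathcal H$ that it occupies. The summand $HH(N_k)$ corresponds to the generators with $k(\mathbf x)=k$.

By [J1, Lemma 4.7], $\mathfrak s(\mathbf x)-\mathfrak s(\mathbf y)$ is dual to a cycle made of paths joining $\mathbf x$ and $\mathbf y$ along the $\alpha$- and $\beta$-curves. The right copy of $S$ meets the Heegaard surface in the intervals of $\mathcal Z$. These miss the $\beta$-curves. Each $\alpha$-circle that they meet is cut into a right arc of $\mathcal H$ and an arc of $\mathcal H_I$. So the cycle has intersection number $k(\mathbf x)-k(\mathbf y)$ with $S$, up to a universal sign. This identifies the gradings.

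Finally, $N_0\simeq N(C\cup W)$, with $C$ as in the proof of Lemma 3.1. The generators for $C\cup W$ occupy no arcs. Erasing the arcs gives a sutured diagram with the same complex. It describes $W$ with its left end added to $R_+$ and its right end added to $R_-$, which is $(M',\gamma')$. ∎

## 4. The boundary modules are fixed

Keep the notation of Proposition 3.2. Put $V=H(N_0)$ and $\Phi=\Phi_{N_1}$. Let $T$ be a torus counted by $\ell(S)$. The curve $S\cap T$ carries a single interval $s$. This interval is solitary, because its component of $S$ is not a disc.

**Proposition 4.1.** *The bimodule $N_1$ fixes $s$ with multiplicity $\dim V$.*

*Proof.* Write $B=B_s$ and $x=x_s$. Cutting $T$ along $S\cap T$ gives an annulus with two spanning sutures, each joining a point at the left end to the same point at the right end. So a neighbourhood of this annulus in $W$ has the form $O\times I$ with vertical sutures, where $O$ is a collar of $S\cap T$ in $S$.

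**Step 1: adding an annulus.** Let $\mathcal Z_G$ be the arc diagram with two intervals, carrying points $q_1<q_2$ and $\bar q_1<\bar q_2$. Its surface $G$ is an annulus, and both intervals are solitary. Let $A_G$ be its one-strand algebra. Let $B_G$ and $B^\circ$ be the modules of the first and second intervals. Let $x_G\in\mathrm{End}(B_G)$ be the class from Lemma 2.1.

Join the end of $Z_s$ to the start of the first interval of $\mathcal Z_G$. This gives an arc diagram $\mathcal Z^+$ for the boundary sum $S^+=S\natural G$. Let $A^+$ be its one-strand algebra. The joined interval is solitary. Call its module $B^+$, and let $x^+$ be its class from Lemma 2.1.

Form the corresponding cobordism $W^+=W\natural(G\times I)$ by gluing along a strip around a vertical suture. Put $\Phi^+=-\otimes^LN(W^+)$.

Setting to zero the strands that cross the junction gives an algebra map
$$\mathcal A(\mathcal Z^+)\to\mathcal A(\mathcal Z\sqcup\mathcal Z_G).\tag{4}$$
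On one-strand parts this is a surjection $A^+\to A\times A_G$. We use it to regard $A$-modules and $A_G$-modules as $A^+$-modules. In particular, $B^\circ$ is the module of the second interval of $\mathcal Z_G$, viewed in $\mathcal Z^+$.

Let $e\in A^+$ be the sum of the idempotents from $\mathcal Z$. Then $(1-e)A^+e=0$. So projective $A_G$-modules remain projective over $A^+$, and $D(A_G)\to D(A^+)$ is fully faithful. Also, the exact functor $X\mapsto Xe$ is left adjoint to the inclusion of $A$-modules:
$$\mathrm{Hom}_{D(A^+)}(X,X')=\mathrm{Hom}_{D(A)}(Xe,X')\qquad\text{for }X'\in D(A).$$
In particular, $D(A)\to D(A^+)$ is fully faithful, and $\mathrm{Hom}_{D(A^+)}(B_G,B)=0$.

**Step 2: the action of $\Phi^+$ on the two pieces.** We claim that there are natural isomorphisms
$$\Phi^+(X)\cong\Phi(X)\quad(X\in D(A)),\qquad\Phi^+(X)\cong V\otimes X\quad(X\in D(A_G)).\tag{5}$$

Let $J$ be the cobordism from $S\sqcup G$ to $S^+$ obtained by gluing $S\times I$ and $G\times I$ along only the right half of the strip. To get a diagram for $J$, take a diagram for the identity of $S^+$. Then declare a short arc of its left boundary, at the junction, to be sutured boundary. This discards exactly the curves whose left outputs cross the junction. Hence $N(J)\simeq\mathcal A(\mathcal Z\sqcup\mathcal Z_G)$, with right action given by (4).

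There is a diffeomorphism of cobordisms
$$J\cup W^+\cong\big(W\sqcup(G\times I)\big)\cup J.$$
Indeed, both sides consist of $W$ and $G\times I$, glued along a part of the strip that reaches the right end and misses the left end.

Using a disjoint union of diagrams, the one-strand part of $N(W\sqcup(G\times I))$ is $(N_1\otimes\mathbb F)\oplus(N_0\otimes A_G)$. Since $N_0\simeq V$, the gluing theorem gives (5).

**Step 3: the symmetry.** Say that $\Phi^+$ is *scalar on $X$* if some isomorphism $\Phi^+(X)\cong V\otimes X$ carries $\Phi^+(h)$ to $1\otimes h$ for all $h\in\mathrm{End}(X)$. If $\mathrm{End}(X)$ is commutative, then $1\otimes h$ is central in $\mathrm{End}(V\otimes X)$. In that case every isomorphism $\Phi^+(X)\cong V\otimes X$ has this property.

By (5) and full faithfulness, $\Phi^+$ is scalar on $B_G$ and on $B^\circ$.

The surface $\Pi=O\natural G$ is a pair of pants. Two of its boundary circles lie in $\partial S^+$, and they carry the intervals of $B^+$ and $B^\circ$. The cobordism $W^+$ contains $\Pi\times I$, with vertical sutures over these two circles. Let $\sigma$ be a half twist of $S^+$, supported in $\Pi$, that exchanges the two circles together with their positive arcs. Then $\sigma\times\mathrm{id}$ extends by the identity to a diffeomorphism of $W^+$ preserving the sutures.

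Therefore the mapping cylinder of $\sigma$ commutes with $W^+$. This cobordism is invertible, so its bimodule defines an autoequivalence $\Psi$ with $\Psi\Phi^+\cong\Phi^+\Psi$. Lemma 3.1 gives $\Psi(B^\circ)\cong B^+$. Hence $\Phi^+$ is scalar on $B^+$ as well.

**Step 4: a factorization of $x^+$.** The span of $b_{q_1},b_{q_2}$ in $B^+$ is the submodule $B_G$, and the quotient is $B$. This gives an exact triangle
$$B_G\xrightarrow{\ i\ }B^+\xrightarrow{\ \pi\ }B\xrightarrow{\ \delta\ }B_G.\tag{6}$$
We claim that
$$x^+=i\circ x_G\circ\delta\circ x\circ\pi.\tag{7}$$

Let $p_0,\dots,p_d$ be the sequence defining the resolution of $B$ over $A$. The sequence for the resolution $P^+$ of $B^+$ is $p_0,\dots,p_d,q_1,\bar q_2$. The last two summands of $P^+$ form a quotient complex, which is the resolution $P_G$ of $B_G$.

The morphism $x\pi$ is represented by $[\xi_d\mapsto b_{\bar p_d}]:P^+\to B$. To compute $\delta x\pi$, lift this map to $B^+$ and take its differential. The result is $[\xi_{d+1}\mapsto b_{q_1}]$, which is the projection $P^+\to P_G$ followed by the augmentation $P_G\to B_G$. Composing with $ix_G$ gives $[\xi_{d+2}\mapsto b_{q_2}]=x^+$. This proves (7).

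**Step 5: conclusion.** Choose an isomorphism $\psi^+:\Phi^+(B^+)\to V\otimes B^+$. We have $\Phi^+(B_G)\cong V\otimes B_G$ and $\mathrm{Hom}(B_G,B)=0$. So $\psi^+$ extends to a morphism of triangles $(\psi_G,\psi^+,\psi)$, from $\Phi^+$ applied to (6) to $V$ tensored with (6).

The functor $X\mapsto Xe$ kills the first term of each triangle, so it turns $\psi$ into an isomorphism. By (5), the source and target of $\psi$ lie in $D(A)$. Thus $\psi:\Phi(B)\to V\otimes B$ is an isomorphism, and then so is $\psi_G$.

Under these three isomorphisms, $\Phi^+$ sends $i,\pi,\delta$ to $1\otimes i$, $1\otimes\pi$, $1\otimes\delta$. By Step 3 and Lemma 2.1, it sends $x_G$ to $1\otimes x_G$ and $x^+$ to $1\otimes x^+$. By Lemma 2.1 we can write
$$\psi\,\Phi(x)\,\psi^{-1}=\omega\otimes x+\theta\otimes1,\qquad\omega,\theta\in\mathrm{End}(V).$$
Apply $\Phi^+$ to (7) and use $\delta\pi=0$:
$$1\otimes x^+=\omega\otimes(ix_G\delta x\pi)+\theta\otimes(ix_G\delta\pi)=\omega\otimes x^+.$$
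Since $x^+\ne0$, we get $\omega=1$, as required. ∎

## 5. Proofs of the main results

**Proof of Theorem A.** The tori counted by $\ell(S)$ give $\ell(S)$ distinct solitary intervals. By Propositions 3.2 and 4.1, $N_1$ fixes each of them with multiplicity $\dim SFH(M',\gamma')$. Theorem 2.2 gives
$$\dim SFH_1=\dim HH(N_1)\ge\ell(S)\dim SFH(M',\gamma').\qquad∎$$

**Proof of Theorem B.** We may assume $\ell\ge1$, so $\alpha\ne0$. By [G, Lemma 0.7], the class dual to $\alpha$ is represented by a groomed surface $S$ giving a taut decomposition. *Groomed* means that $S$ meets each component $R$ of $R(\gamma)$ in one of two ways:

- in parallel, coherently oriented, nonseparating closed curves; or
- in arcs, with the geometric intersection number of $\partial S$ and each component of $\partial R$ equal to the absolute value of the algebraic one.

Let $T$ be one of the $\ell$ tori. Since $\alpha=\pm1$ on its sutures, $S\cap T$ is a single curve meeting each suture once. This curve bounds no disc, because $T$ is incompressible.

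Closed components of $S$ vanish in $H_2(M,\partial M)$ by hypothesis, so we discard them. By [J2, Lemma 4.5], we can then make $S$ good without changing the decomposed manifold $(M',\gamma')$. This isotopy moves only the boundary curves that miss the sutures, so $\ell(S)\ge\ell$.

Every boundary component of $M'$ carries a suture. Decomposing $M'$ along the discarded components gives a taut manifold, so $(M',\gamma')$ is itself taut [G, Lemma 0.4]. Hence $SFH(M',\gamma')\ne0$ by [J2, Theorem 1.4].

So $SFH_0$ is an extreme nonzero summand for the $\alpha$-grading, and Theorem A gives the inequality at that end. The sign in Proposition 3.2 is universal, so the same argument for $-\alpha$ gives the inequality at the other end. ∎

**Proof of Corollary C.** (1) Take $M=Y(K)$, the exterior with two meridional sutures, and take $S=R$. Then $\ell(S)=1$ and $SFH(M)=\widehat{HFK}(Y,K)$ by [J1, Proposition 9.2]. The grading dual to $[R]$ is the Alexander grading, up to sign and shift. By [J2, Theorem 1.5],
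$$SFH_0\cong SFH(Y(R))\cong\widehat{HFK}(Y,K,[R],g).$$
If this group vanishes, there is nothing to prove. Otherwise, the adjunction inequality and the symmetry of knot Floer homology [OS1] show that the extreme Alexander gradings are $\pm g$. So $SFH_1$ is the summand in grading $g-1$ or $1-g$. These have equal dimension, and Theorem A gives the inequality.

For a minimal genus Seifert surface in $S^3$, the manifold $S^3(R)$ is taut. The top term is then nonzero, and so the next-to-top term is nonzero too.

(2) The sutured exterior $S^3(L)$ is taut. Its boundary tori are incompressible, because $L$ is non-split with at least two components. Apply Theorem B to the class $\alpha$ taking the value $1$ on every oriented meridian. By [J1, Proposition 9.2] and [OS2, Theorem 1.1], $SFH(S^3(L))$ with this grading is $\widehat{HFK}(L)$ with its Alexander grading. ∎

## References

[AGW] D. Auroux, J. E. Grigsby, S. Wehrli, *Sutured Khovanov homology, Hochschild homology, and the Ozsváth–Szabó spectral sequence*, arXiv:1303.1986.

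[BV] J. Baldwin, D. S. Vela-Vick, *A note on the knot Floer homology of fibered knots*, Algebr. Geom. Topol. 18 (2018).

[BD] F. Binns, S. Dey, *Rank bounds in link Floer homology and detection results*, arXiv:2201.03048.

[BW] F. Binns, S. Wan, *The next-to-top term of the knot Floer homology of some non-fibered knots*, arXiv:2608.03900.

[BrD] C. Brav, T. Dyckerhoff, *Relative Calabi–Yau structures*, arXiv:1606.00619.

[CH] Z. Cheng, M. Hedden, *Knot Floer homology of positive braids*, arXiv:2504.13005.

[G] D. Gabai, *Foliations and the topology of 3-manifolds. II*, J. Differential Geom. 26 (1987).

[HW] M. Hedden, L. Watson, *On the geography and botany of knot Floer homology*, Selecta Math. 24 (2018).

[J1] A. Juhász, *Holomorphic discs and sutured manifolds*, Algebr. Geom. Topol. 6 (2006).

[J2] A. Juhász, *Floer homology and surface decompositions*, Geom. Topol. 12 (2008).

[J3] A. Juhász, *The sutured Floer homology polytope*, Geom. Topol. 14 (2010).

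[LOT] R. Lipshitz, P. Ozsváth, D. Thurston, *Bimodules in bordered Heegaard Floer homology*, Geom. Topol. 19 (2015).

[N] Y. Ni, *The next-to-top term in knot Floer homology*, arXiv:2104.14687.

[OS1] P. Ozsváth, Z. Szabó, *Holomorphic disks and knot invariants*, Adv. Math. 186 (2004).

[OS2] P. Ozsváth, Z. Szabó, *Holomorphic disks, link invariants and the multi-variable Alexander polynomial*, Algebr. Geom. Topol. 8 (2008).

[Z1] R. Zarev, *Bordered Floer homology for sutured manifolds*, arXiv:0908.1106.

[Z2] R. Zarev, *Joining and gluing sutured Floer homology*, arXiv:1010.3496.

[Zh] K. Zhu, *Torsion order and the next-to-top term of knot Floer homology*, arXiv:2611.24539.
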